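\documentclass{amsart}
\usepackage{amsthm,amsmath,amssymb}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\Spa}{Spa}
\DeclareMathOperator{\Spd}{Spd}
\DeclareMathOperator{\dimtrg}{dim.trg}
\def\Div{\mathrm{Div}}
\def\sRHom{R\mathcal{H}om}
\def\ZZ{\mathbb{Z}}
\def\WW{\mathbb{W}}
\def\Ql{\overline{\mathbb{Q}}_\ell}
\def\kb{\overline{k}}
\def\cA{\mathcal{A}}\def\cB{\mathcal{B}}\def\cC{\mathcal{C}}\def\cD{\mathcal{D}}
\def\cE{\mathcal{E}}\def\cG{\mathcal{G}}\def\cH{\mathcal{H}}\def\cI{\mathcal{I}}
\def\cM{\mathcal{M}}\def\cN{\mathcal{N}}\def\cO{\mathcal{O}}\def\cQ{\mathcal{Q}}
\def\cR{\mathcal{R}}\def\cU{\mathcal{U}}\def\cV{\mathcal{V}}\def\cX{\mathcal{X}}
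\def\cZ{\mathcal{Z}}
\def\fc{\mathfrak{c}}\def\fv{\mathfrak{v}}\def\fo{\mathfrak{o}}\def\fm{\mathfrak{m}}
\def\bK{\mathbf{K}}\def\bA{\mathbf{A}}\def\bS{\mathbf{S}}
\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\swapnumbers
\theoremstyle{plain}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{cor}[subsubsection]{Corollary}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem*{mthloc}{Main Theorem (Local Part)}
\newtheorem*{mthglob}{Main Theorem (Global Part)}
\numberwithin{equation}{subsection}

\title[Cohomological fundamental lemma of Jacquet--Rallis]{The cohomological fundamental lemma of Jacquet--Rallis in equal and mixed characteristics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Yun lifted the Fundamental Lemma of Jacquet--Rallis to an isomorphism of cohomology groups over local fields of characteristic $p>\max\{n,2\}$. We establish this isomorphism over every non-Archimedean local field, $p$-adic fields included, and for every regular semisimple orbit. It comes from an action of $\GL_2$. We also extend Yun's global isomorphism to the whole regular semisimple locus of the Hitchin base, in every characteristic.
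\end{abstract}

\maketitle

\section{Introduction}

\subsection{The Fundamental Lemma and its cohomological form}
Let $F$ be a non-Archimedean local field with ring of integers $\cO$, uniformizer $\varpi$ and residue field $k$ of characteristic $p$. Let $E/F$ be an unramified quadratic \'etale algebra with residue algebra $k'$. We write $\eta$ for the associated quadratic character of $F^\times$ or of $\Gal(\kb/k)$.

An integral orbit in the Jacquet--Rallis comparison \cite{JR} has invariants $(a,b)\in\cO^{2n}$. They determine an $\cO$-algebra $R_a$ of rank $n$ and a map $R_a\to R_a^\vee$ with determinant $\Delta_{a,b}$. The orbit is \emph{regular semisimple} if $\Delta_{a,b}\neq0$; in that case put $m=\val_F(\Delta_{a,b})$. Let $M_{i,a,b}$ be the space of $R_a$-lattices between $R_a$ and $R_a^\vee$ of colength $i$ in $R_a^\vee$. Let $N_{a,b}$ be the analogous space of self-dual lattices over $\cO_E$. These are perfections of projective $k$-schemes (see \S\ref{ss:spaces}). In \cite[\S2]{Y}, Yun reduced the Fundamental Lemma to the identity
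\begin{equation}\label{eq:count}
\sum_{i=0}^m\eta(\varpi)^i\#M_{i,a,b}(k)=\#N_{a,b}(k).
\end{equation}
His main theorem \cite[Theorem 2.7.1]{Y} is finer. It gives an isomorphism of $\Frob_k$-modules, in each degree $j$,
\begin{equation}\label{eq:main}
\bigoplus_{i=0}^mH^j(M_{i,a,b}\otimes\kb,\Ql)\otimes\eta^i\cong H^j(N_{a,b}\otimes\kb,\Ql),
\end{equation}
provided that $F$ has characteristic $p>\max\{n,2\}$, the algebra $R_a\otimes F$ is \'etale, and $\eta(\Delta_{a,b})=1$.

The numerical statement has since been extended a great deal. Gordon's appendix to \cite{Y} transfers it to $p$-adic fields with $p$ large. W.~Zhang \cite{Z} and Beuzart-Plessis \cite{BP} found new proofs, the latter for all $p$-adic fields. Bartling and Ito \cite{BI} point out that their method of close fields carries the group version to every positive characteristic. The version for the spherical Hecke algebra is due to Leslie \cite{L} over $p$-adic fields, and to Wang and Z.~Zhang \cite{WZ}, by geometric methods, in characteristic $p>2n$. Point counts, however, only see the alternating sum over $j$ in \eqref{eq:main}. To our knowledge, \eqref{eq:main} has remained open both for $p$-adic fields and in small positive characteristic.

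\subsection{Main results}
We remove all three hypotheses. Let $\iota$ be the involution of $M_{a,b}=\coprod_iM_{i,a,b}$ sending a lattice to its dual.

\begin{mthloc}
Let $F$ be any non-Archimedean local field, $\ell\neq p$ a prime, $n\geq1$, and $(a,b)\in\cO^{2n}$ with $\Delta_{a,b}\neq0$. Let $j\geq 0$.
\begin{enumerate}
\item The module $\bigoplus_iH^j(M_{i,a,b}\otimes\kb,\ZZ_\ell)$ carries a natural polynomial action of $\GL_2$ of degree $m$, commuting with $\Frob_k$. The matrix $\mat100z$ acts on the $i$-th summand by $z^i$, and $\mat0110$ acts by $\iota^*$.
\item The matrix $\mat111{-1}$ induces an isomorphism \eqref{eq:main} of $\Frob_k$-modules. If $\ell$ is odd, it does so already with $\ZZ_\ell$-coefficients.
\end{enumerate}
\end{mthloc}

The integral statement fails for $\ell=2$: when $m=1$ and $E$ is a field, the two sides are $\ZZ_2\oplus\ZZ_2(\eta)$ and $\ZZ_2[\Gal(k'/k)]$. By the representation theory of $\mathfrak{sl}_2$, part (1) has the following consequence.

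\begin{cor}
For $i<m/2$ and all $j$, the $\Frob_k$-module $H^j(M_{i,a,b}\otimes\kb,\Ql)$ is a direct summand of $H^j(M_{i+1,a,b}\otimes\kb,\Ql)$.
\end{cor}

Yun's global theorem \cite[Theorem 4.4.1]{Y} compares Hitchin-type fibrations $f_i:\cM_i\to\cA\times\cB$ and $g:\cN\to\cA\times\cB$, recalled in \S\ref{ss:Hit}. It holds in characteristic $p>\max\{n,2\}$, over a locus of integral spectral curves with bounded Serre invariant, for twisting divisors whose degrees are large in terms of the bound. These restrictions can also be dropped.

\begin{mthglob}
Over any field in which $\ell$ is invertible, and for arbitrary twisting line bundles, there is a natural isomorphism
\[
\bigoplus_{i=-d}^df_{i,*}L_{d-i}\cong g_*\Ql
\]
on the whole open subset $(\cA\times\cB)^{\mathrm{rs}}$ where $\Delta_{a,b}$ is not identically zero.
\end{mthglob}

\subsection{The approach}
The module $R_a^\vee/R_a$ is the coordinate ring of a zero-dimensional complete intersection in a regular surface, and $M_{a,b}$ is its Hilbert scheme. We deform this complete intersection to $m$ reduced points. Then $M_{a,b}$ becomes the set of subsets of an $m$-element set, and its cohomology becomes $(\ZZ_\ell^2)^{\otimes m}$. As in Springer theory and in \cite{Y}, a smallness estimate lets us extend maps from the generic locus. Here the estimate comes from counting ideals in two variables. It needs no assumption on the spectral curve or on $p$, and it quickly gives the global theorem.

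When $F$ is $p$-adic, we move the points along $\Spd\cO$, as in the fusion construction of Scholze--Weinstein and Fargues--Scholze \cite{SW,FS}. The count of ideals survives as a bound on topological transcendence degrees. The main difficulty is to replace the smoothness of the total space: the Jacobian criterion of \cite[\S IV.4]{FS} concerns the Fargues--Fontaine curve, which omits the point $\varpi=0$. We prove the required form of Poincar\'e duality directly. Following an idea from the proof of that criterion, we compare small neighborhoods with their linearizations. We do so by exhibiting both as quotients, with acyclic fibers, of one infinite-dimensional polydisc.

\subsection{Plan of the paper}
In \S\ref{s:loc} we define the local spaces and count ideals. In \S\ref{s:glob} we prove the global part of the Main Theorem. In \S\ref{s:def} we construct the deformation over $\Spd\cO$ and prove its smallness. In \S\ref{s:dual} we prove the duality statement, and in \S\ref{s:pf} we deduce the local part.

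\subsection{Notations}
\subsubsection{} Functors on complexes are derived. For an open subspace $O$, we write $\Lambda_O$ for the extension by zero of the constant sheaf $\Lambda$.

\subsubsection{}\label{n:schur} Let $\Sigma_m$ be the symmetric group and $\bS_m=\End((\ZZ^2)^{\otimes m})^{\Sigma_m}$ the Schur algebra. A \emph{polynomial action of $\GL_2$ of degree $m$} on a $\Lambda$-module is an action of $\bS_m\otimes\Lambda$; a matrix $h$ acts through $h^{\otimes m}$. We identify $(\ZZ^2)^{\otimes m}$ with functions on the set of subsets of $\{1,\dots,m\}$. Then $\mat0110$ acts by passing to the complement, and $\mat100z$ acts by $\sum z^i\mathbf{e}_i$, where $\mathbf{e}_i\in\bS_m$ is the projector onto subsets of size $i$.

\section{Local formulation}\label{s:loc}

\subsection{Invariants and lattices}\label{ss:inv}
We use the Hermitian normalization $a_i,b_i\in\cO$, which also makes sense for $p=2$. For odd $p$, rescaling $t$ by a purely imaginary unit gives the normalization of \cite[\S2.2]{Y}.

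Let $B$ be a ring and $(a,b)=(a_1,\dots,a_n,b_0,\dots,b_{n-1})\in B^{2n}$. Put
\[
P=t^n-a_1t^{n-1}+\dots+(-1)^na_n,\qquad R_a=B[t]/(P).
\]
We identify $R_a$ with the module $V=B[t]_{<n}$ of polynomials of degree $<n$. Let $\lambda:V\to B$ be the coefficient of $t^{n-1}$. The pairing $\lambda(yy')$ on $R_a$ is perfect, so it identifies $R_a^\vee$ with $V$. There is a unique $Q\in V$ with $\lambda(Qt^i)=b_i$ for $0\le i<n$. The map $R_a\to R_a^\vee$ is multiplication by $Q$, and $\Delta=\Delta_{a,b}$ is its determinant, up to sign. We use $c=(P,Q)$ as coordinates on the space $\fc\cong\mathbb{A}^{2n}$ of invariants.

Suppose that $\Delta(c)$ is a nonzerodivisor. A \emph{$c$-lattice} is a finite projective $B$-submodule $\cE\subset V$ that contains $Q$ and is stable under $t$. It contains $QV\supset\Delta V$, and it has the form $J/(P)$ for an ideal $J\supset K:=(P,Q)$ of $B[t]$. Its dual for the form $\langle y,y'\rangle=\lambda(yy'/Q)$ on $V[1/\Delta]$ is the $c$-lattice
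\[
\iota\cE=\{y\in V\mid y\cE\subset QV\}.
\]
Thus $\iota$ replaces $J/K$ by its annihilator in $B[t]/K$.

Let $\fv=\mathfrak{gl}_n\times\mathbb{A}^n\times(\mathbb{A}^n)^\vee$, of dimension $r=n^2+2n$. The group $\GL_n$ acts by $h\cdot(\phi,u,v)=(h\phi h^{-1},hu,vh^{-1})$. Define
\[
\chi:\fv\to\fc,\qquad \chi(\phi,u,v)=\bigl(\det(t-\phi),\ v\adj(t-\phi)u\bigr),
\]
and write $\Delta(x)=\Delta(\chi(x))$. The triple $(t,Q,\lambda)$ on $V$ defines an affine-linear map $s:\fc\to\fv$.

\begin{lemma}\label{l:mat}
\begin{enumerate}
\item[]
\item Suppose $\Delta(c)$ is a nonzerodivisor. Then $c$-lattices with a basis $\beta:B^n\cong\cE\subset V$ correspond bijectively to points $x\in\fv(B)$ with $\chi(x)=c$, via $x=\beta^{-1}\cdot s(c)$.
\item The map $\Psi:\GL_n\times\fc\to\fv$, $(h,c)\mapsto h\cdot s(c)$, pulls the standard volume form back to $\pm dh\,dc$, where $dh$ is the bi-invariant volume form over $\ZZ$.
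\end{enumerate}
\end{lemma}
\begin{proof}
Let $x=(\phi,u,v)$ with $\chi(x)=(P,Q)$, and put $\beta_x(y)=v\adj(t-\phi)y\in V$. Then
\[
\beta_x\phi=t\beta_x,\qquad\lambda\beta_x=v,\qquad\beta_xu=Q.
\]
The first two identities characterize $\beta_x$, since they give $\lambda(t^j\beta_xy)=v\phi^jy$. The image of $\beta_x$ contains $\Delta V$. So in (1) the map $\beta_x$ is injective and is a basis of a $c$-lattice. Conversely, if $x=\beta^{-1}\cdot s(c)$, then $\phi$ has characteristic polynomial $P$ and $\beta=\beta_x$, whence $\chi(x)=c$. This proves (1).

The same argument shows that $\Psi$ is an isomorphism onto the open set where $\beta_x$ is invertible. The volume form on $\fv$ is $\GL_n$-invariant. Its pullback is therefore $dh\,dc$ times a unit of $\ZZ[\fc]$.
\end{proof}

\subsection{The local moduli spaces}\label{ss:spaces}
For a perfect $k$-algebra $R$, let $W(R)$ be the ring of $\cO$-Witt vectors; it is $R[[\varpi]]$ if $F$ has characteristic $p$. Let $c=(a,b)\in\fc(\cO)$ with $\Delta(c)\ne0$.

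Define $M_{a,b}(R)$ to be the set of $c$-lattices over $W(R)$, and let $M_{i,a,b}$ be the open and closed part where $V/\cE$ has length $i$. These are bounded closed subfunctors of the Witt vector affine Grassmannian, hence perfections of projective $k$-schemes \cite{Zhu,BS}. Let $\sigma$ be the involution of $k'/k$. Self-duality for the Hermitian form $\langle y,\sigma y'\rangle$ gives
\[
N_{a,b}(R)=\{\cE'\in M_{a,b}(R\otimes_kk')\mid\sigma\cE'=\iota\cE'\}.
\]
In characteristic $p$ these spaces are the perfections of the schemes of \cite[\S2.7]{Y}, and so have the same cohomology.

\begin{lemma}\label{l:12}
In the local part of the Main Theorem, (1) implies (2).
\end{lemma}
\begin{proof}
If $E/F$ is split, then $N_{a,b}\cong M_{a,b}$ and $\eta=1$. Otherwise $N_{a,b}$ is the twist of $M_{a,b}$ by $\iota$ along $k'/k$. Both sides of \eqref{eq:main} are then $H^j(M_{a,b}\otimes\kb)$, with Frobenius acting by $\mat100{-1}\Frob_k$ on the left and by $\mat0110\Frob_k$ on the right. Now use
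\[
\mat111{-1}\mat100{-1}=\mat0110\mat111{-1},\qquad\det\mat111{-1}=-2.\qedhere
\]
\end{proof}

\subsection{Counting ideals}\label{ss:count}
Let $\fo$ be a DVR with uniformizer $\xi$, and let $\Theta\subset\fo$ be a subset surjecting onto the residue field. We consider subrings $\fo_1\subset\fo$ that are DVRs with uniformizer $\xi$. An ideal of $\fo[t]$ is \emph{defined over} $\fo_1$ if it is generated by elements of $\fo_1[t]$. Since $\fo$ is faithfully flat over $\fo_1$, this property is preserved by finite intersections.

We say that some ideals \emph{need at most $\nu$ parameters} if there are $\nu$ elements of $\Theta$ such that the ideals are defined over every $\fo_1$ containing those elements. Put $\fm=(\xi,t)$. The next lemma is a form, for any DVR, of the Brian\c{c}on--Iarrobino bound on the dimension of punctual Hilbert schemes \cite{Br,I}.

\begin{lemma}\label{l:one}
An $\fm$-primary ideal $J\subset\fo[t]$ of colength $i$ needs at most $i-1$ parameters.
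\end{lemma}
\begin{proof}
The coefficients of $t^j$ in the elements of $J$ of degree $\leq j$ form an ideal $(\xi^{\mu_j})$. We have $\mu_0\geq\dots\geq\mu_{h-1}>\mu_h=0$ for some $h\ge1$, and $\sum\mu_j=i$. Put $\delta_j=\mu_{j-1}-\mu_j$. Choose $p_j\in J$ with leading term $\xi^{\mu_j}t^j$. Then $p_0,\dots,p_h$ generate $J$, and
\[
\xi^{\delta_j}p_j=tp_{j-1}+\sum_{l<j}c_{jl}p_l\qquad(1\le j\le h)
\]
with $c_{jl}\in\fo$. Changing the choice of $p_j$ moves each $c_{jl}$ freely in its class modulo $\xi^{\delta_j}$. Proceeding in increasing order of $j$, we may thus assume that each $c_{jl}$ has the form $\sum_{0\le s<\delta_j}\theta_s\xi^s$ with $\theta_s\in\Theta$. This uses $\sum j\delta_j=i$ elements of $\Theta$.

The polynomials $q_j=\xi^{-\mu_j}p_j$ satisfy $q_0=1$ and
\[
q_j=tq_{j-1}+\sum_{l<j}c_{jl}\xi^{\mu_l-\mu_{j-1}}q_l.
\]
Hence they have coefficients in $\ZZ[\xi,c_{jl}]$, and $J+(\xi)=(\xi,q_h)$. As $J$ is $\fm$-primary, $q_h\equiv t^h$ modulo $\xi$. The coefficient of $t^{h-1}$ gives $\sum_jc_{j,j-1}\equiv0$ modulo $\xi$. Since $\delta_h\geq1$, we may use $-\sum_{j<h}c_{j,j-1}$ in place of $\theta_0$ in the expansion of $c_{h,h-1}$. This saves one parameter.
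\end{proof}

\begin{lemma}\label{l:two}
Let $K\subset\fo[t]$ be $\fm$-primary and let $I,J$ be ideals containing $K$. There is an ideal $H$ of colength $w\geq1$, with $K\subset H\subset I\cap J$, such that $I,J,H$ together need at most $2w-2$ parameters. If $K\neq\fm$, one can achieve $2w-3$.
\end{lemma}
\begin{proof}
If $K=\fm$, take $H=\fm$; no parameter is needed. If $K\ne\fm$ and $I\cap J\supset\fm$, take any $H\supset K$ of colength $2$; one parameter suffices.

Otherwise take $H=I\cap J$, so that $w\geq2$. If $I=J$, we need at most $w-1\leq2w-3$ parameters. If $I\neq J$, one of the two has colength $<w$, and we need at most $(w-1)+(w-2)$.
\end{proof}

\section{Global formulation}\label{s:glob}
In this section only, $k$ is any field in which $\ell$ is invertible.

\subsection{Complete intersections in a surface}
Let $Y$ be a smooth quasi-projective surface over $k$. Let $\cH\subset\Hilb^m(Y)$ be the open locus of local complete intersections $Z$, and $\cH^\circ\subset\cH$ the locus where $Z$ is \'etale. Let $\cH_i$ classify pairs $T\subset Z$, with $Z\in\cH$ and $T$ of length $i$. The projection $\rho_i:\cH_i\to\cH$ is proper.

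\begin{lemma}\label{l:sm}
The map $\cH_i\to\Hilb^i(Y)$ is smooth of relative dimension $2(m-i)$. Hence $\cH_i$ is smooth of pure dimension $2m$.
\end{lemma}
\begin{proof}
Suppose $T_0\subset Z_0$ is given over an Artin local ring, and $T$ lifts $T_0$ to a thickening. Near each of its points, $Z_0$ is cut out by two equations. Lift them to the ideal of $T$. The lifts form a regular sequence on the closed fiber, so they cut out a flat deformation $Z\supset T$. This proves smoothness.

If $K\subset J$ are the ideals of $Z$ and $T$ at a geometric point, the relative tangent space is $\Hom(K/K^2,J/K)$. It has dimension $2(m-i)$, because $K/K^2$ is free of rank two over $\cO_Z$. Finally, $\Hilb^i(Y)$ is smooth of pure dimension $2i$ by \cite{Fo}.
\end{proof}

\begin{prop}\label{p:small}
The part of $\cH_i\times_\cH\cH_j$ lying over $\cH-\cH^\circ$ has dimension at most $2m-1$.
\end{prop}
\begin{proof}
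Take a point $(T_1,T_2,Z)$ over an algebraically closed field $\Omega$. Each point $y$ of $Z$, with local coordinates $(\xi,t)$, is defined over a field of transcendence degree $\leq2$ over $k$. Apply Lemma \ref{l:two} at $y$, with $\fo=\Omega[[\xi]]$ and $\Theta=\Omega$.

We obtain a subscheme $T\subset Z$ of length $w=\sum w_y$ containing $T_1$ and $T_2$. Since $Z$ is not reduced, $T,T_1,T_2$ are defined over a field of transcendence degree at most $\sum_y(2+2w_y-2)-1=2w-1$. By Lemma \ref{l:sm}, the $Z$ containing $T$ form a scheme of dimension $2(m-w)$. The sum is $2m-1$.
\end{proof}

\subsection{Matching on the Hilbert scheme}
Let $\pi:Y'\to Y$ be an \'etale double cover with involution $\sigma$, and write $\pi_*\Ql=\Ql\oplus L$. The local system $L^{\boxtimes i}$ descends to $\Sym^iY$. Let $L_i$ be its pullback to $\cH_i$ by the cycle of $T$.

Put $Z'=\pi^{-1}(Z)$. As $Z'$ is finite, flat and Gorenstein over the base, taking annihilators defines an involution $\iota$ on its flat closed subschemes, compatible with base change. Let $\rho':\cH'\to\cH$ classify the flat subschemes $T'\subset Z'$ with $\sigma T'=\iota T'$.

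\begin{prop}\label{p:match}
There is a natural isomorphism $\bigoplus_i\rho_{i,*}L_i\cong\rho'_*\Ql$ on $\cH$.
\end{prop}
\begin{proof}
\'Etale locally on $\cH$, the cover $Z'\to Z$ splits and $\cH'\cong\coprod_i\cH_i$. So $\cH'$ is proper over $\cH$ and smooth of pure dimension $2m$. Proposition \ref{p:small} also applies to fiber products involving $\cH'$.

Let each of $\bK_1,\bK_2$ be one of the two complexes in the statement. Let $\bA$ be the restriction of $\bK_1$ to $\cH-\cH^\circ$, extended by zero. By proper base change and Poincar\'e duality,
\[
\RHom(\bA,\bK_2)=R\Gamma(\cZ,\omega_\cZ\otimes L'[-4m]).
\]
Here $\cZ$ is the relevant fiber product over $\cH-\cH^\circ$, $\omega_\cZ$ is its dualizing complex, and $L'$ is a local system. Since $\dim\cZ\leq2m-1$, this complex lies in degrees $\geq2$. Hence restriction to $\cH^\circ$ is bijective on $\Hom(\bK_1,\bK_2)$, and it is enough to construct the isomorphism there.

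Over $\cH^\circ$ all the maps are finite \'etale, and the fiber of $\rho'$ at $Z$ is the set of sections of $Z'\to Z$. The isomorphism is Yun's binomial expansion \cite[Lemma 4.2.3]{Y}:
\[
\bigoplus_{T\subset Z}\bigotimes_{z\in T}L_z=\bigotimes_{z\in Z}(\Ql\oplus L_z)=\bigotimes_{z\in Z}(\pi_*\Ql)_z=(\rho'_*\Ql)_Z.\qedhere
\]
\end{proof}

\subsection{The global matching theorem}\label{ss:Hit}
Let $X$ be a smooth projective geometrically connected curve, $\pi:X'\to X$ an \'etale double cover, and $\cD,\cD_0$ line bundles on $X$.

The stack $\cM_i$ classifies vector bundles $\cE$ on $X$ of rank $n$ and degree $i$, with maps $\phi:\cE\to\cE\otimes\cD$, $u:\cD_0^{-1}\to\cE$ and $v:\cE\to\cD_0$. The stack $\cN$ classifies Hermitian bundles $\cE'\cong\sigma^*\cE'^\vee$ of rank $n$ on $X'$, with a self-adjoint $\phi:\cE'\to\cE'\otimes\pi^*\cD$ and a map $v:\cE'\to\pi^*\cD_0$; here $u$ is the adjoint of $v$. The invariants $a_j=\operatorname{Tr}\wedge^j\phi$ and $b_j=v\phi^ju$ define maps $f_i$ and $g$ to
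\[
\cA\times\cB=\bigoplus_{j=1}^nH^0(X,\cD^j)\times\bigoplus_{j=0}^{n-1}H^0(X,\cD^j\otimes\cD_0^2).
\]
Put $d=\binom n2\deg\cD+n\deg\cD_0$. One recovers \cite[\S3]{Y} by taking $\cD=\mathcal{L}(D)$ and $\cD_0=\cO_X(D_0)$, where $\pi_*\cO_{X'}=\cO_X\oplus\mathcal L$.

\begin{proof}[Proof of the global part of the Main Theorem]
Let $Y$ be the total space of $\cD$, let $Y'=Y\times_XX'$, and let $m=2d$. For $(a,b)\in(\cA\times\cB)^{\mathrm{rs}}$, let $Y_a\subset Y$ be the spectral curve. View $\cR=\cO_{Y_a}\otimes\cD_0^{-1}$ as a vector bundle of degree $-d$ on $X$. The invariant $b$ gives an $\cO_{Y_a}$-linear map $\cR\to\cR^\vee$, injective on each fiber over the base. Locally on $X$ it is multiplication by $Q$, as in \S\ref{ss:inv}. So its cokernel is a line bundle on a flat subscheme $Z_{a,b}\subset Y$ of length $m$, locally defined by $P=Q=0$. We obtain a morphism $(\cA\times\cB)^{\mathrm{rs}}\to\cH$.

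By the Cayley--Hamilton theorem, a point of $\cM_i$ over $(a,b)$ is an $\cO_{Y_a}$-linear factorization $\cR\to\cE\to\cR^\vee$. All three bundles have rank $n$, so both maps are fiberwise injective. The point therefore amounts to the flat quotient $\cR^\vee/\cE$ of $\cR^\vee/\cR$, that is, to a subscheme $T\subset Z_{a,b}$ of length $d-i$. Thus $\cM_i$ is the pullback of $\cH_{d-i}$. The local system $L_{d-i}$ of \cite[\S4.1]{Y} is by definition the pullback of ours.

Dualizing the factorization replaces $T$ by $\iota T$. Over $X'$, a compatible Hermitian form is an equality $\cE'=\sigma^*\cE'^\vee$ of subsheaves of $\pi^*\cR^\vee$. Hence $\cN$ is the pullback of $\cH'$. Apply proper base change to Proposition \ref{p:match}.
\end{proof}

\section{Deformation over $\Spd\cO$---the moduli spaces}\label{s:def}
We return to the local field $F$. Fix $c^0=(a,b)\in\fc(\cO)$ with $m=\val_F\Delta(c^0)<\infty$. The case $m=0$ is trivial, so assume $m\geq1$. Let $\Lambda$ be a finite quotient of $\ZZ_\ell$.

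\subsection{Recollections on diamonds}
Let $C$ be the completed algebraic closure of $k((\epsilon))$. We work with v-sheaves on perfectoid spaces $S=\Spa(R,R^+)$ over $\Spa(C,\cO_C)$, and with the six functors of \cite{S}. \emph{Smooth} means $\ell$-cohomologically smooth. Recall that $\RHom$ satisfies v-descent, that smooth maps are open, and that smooth pullback commutes with $\sRHom$ \cite[\S\S17, 23]{S}.

\subsubsection{Divisors}\label{r:div}
Let $\Div=(\Spd\cO)^m/\Sigma_m$ be the space $\Div^m_{\mathcal Y}$ of \cite[\S VI.1]{FS}, base changed to $C$. It is a partially proper, locally spatial diamond of finite $\dimtrg$, being the quotient of one by a finite group. A point $D\in\Div(S)$ is a Cartier divisor. It gives a ring $B^+$, complete along an invertible ideal $\cI$. Locally in the v-topology, $\cI$ is generated by
\begin{equation}\label{eq:xi}
\xi=\prod_{s=1}^m(\varpi-[z_s]),\qquad z_s\in R^{\circ\circ},
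\end{equation}
and $B^+$ is the $\xi$-adic completion of $W(R^+)[1/[\epsilon]]$. If all $z_s$ vanish, then $B^+=W(R)$. The sheaves $B^+/\cI^N$, $\cI^N/\cI^{N+1}$ and $\GL_n(B^+/\cI^N)$ are partially proper, representable in locally spatial diamonds and smooth over $\Div$.

The finite projective modules $\cE$ with $\cI(B^+)^n\subset\cE\subset(B^+)^n$ form a closed subspace of a finite union of Schubert varieties. This space is proper over $\Div$ and representable in spatial diamonds. On it the colength is locally constant, and containing a given vector is a closed condition. See \cite[Proposition VI.2.7]{FS} and \cite[Lectures 19--20]{SW}.

\subsubsection{Acyclic maps}\label{r:acyc}
Let $\WW$ be the sheaf $(R,R^+)\mapsto W(R^+)$. In Teichm\"uller coordinates it is a countable product of closed perfectoid discs. Call a map $q$ \emph{acyclic} if, v-locally on its target, it is isomorphic to the projection from a finite power of $\WW$ or of $B^+$. Then $q^*$ is fully faithful on bounded below complexes. Indeed this is v-local, and the proof of \cite[Proposition VI.4.1]{FS} establishes it for limits of successive extensions of closed discs or of affine lines.

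\subsubsection{Dimension}\label{r:dim}
To \emph{adjoin} elements to $C$ means to form the completed algebraic closure of the field they generate. Let $\cZ$ be a partially proper, locally spatial diamond. Suppose that each of its rank one geometric points comes from a subfield obtained by adjoining at most $\delta$ elements to $C$. Then $\dimtrg\cZ\leq\delta$, by the definition in \cite[\S21]{S}.

In this case, let $S$ be spatial and $O\to\cZ\times S$ separated \'etale with $O$ quasicompact. Then $(O\to S)_!\Lambda$ lies in degrees $\leq2\delta$. To see this, first push forward to the image $O'$ of $O$, which is an exact operation. The canonical compactification of $O'\to S$ is the closure of $O'$ in $\cZ\times S$, so it is spatial. The bound $2\delta$ is then part of \cite[Theorem 22.11 and its proof]{S}.

\subsection{The moduli spaces}
For $2\leq N\leq\infty$, with $\cI^\infty=0$, define
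\begin{align*}
\cC_N&=\{(D,c)\mid c\in\fc(B^+/\cI^N),\ \Delta(c)\text{ generates }\cI/\cI^N\},\\
\cX_N&=\{(D,x)\mid x\in\fv(B^+/\cI^N),\ \Delta(x)\text{ generates }\cI/\cI^N\}.
\end{align*}
The conditions on $\Delta$ are locally closed and do not involve $R^+$. So for $N<\infty$ these are partially proper, locally spatial diamonds of finite $\dimtrg$. We have $\chi:\cX_N\to\cC_N$.

Let $\rho:\cQ_N\to\cC_N$ classify $\tilde c$-lattices over $B^+$, where $\tilde c=(P,Q)$ is a lift of $c$. The ideal $(P,Q)$ contains $\cI$, so it is independent of the lift. Hence $\cQ_N$ and its involution $\iota$ are well defined, and they are pulled back from $\cC_2$. By \ref{r:div}, $\rho$ is proper and representable in spatial diamonds, and $\cQ_N=\coprod_i\cQ_{N,i}$ according to colength.

We view $c^0$ as a $C$-point of $\cC_N$, with $\cI=(\varpi^m)$. The fiber of $\rho$ there is the diamond attached to $M_{a,b}\otimes_kC$. Put $\bK=\rho_*\Lambda$. Base change and the comparison theorems \cite[Lemma 15.6]{S}, \cite[Theorem 3.7.2]{H} give
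\begin{equation}\label{eq:stalk}
\bK_{c^0}=R\Gamma(M_{a,b}\otimes\kb,\Lambda).
\end{equation}

\subsection{Smallness}
Put $e=4mr$. Let $\cZ\subset\cX_4\times_{\cC_4}\cQ_4$ be the closed subspace where $D$ has a multiple point.

\begin{prop}\label{p:dim}
We have $\dimtrg\cZ\leq e-1$.
\end{prop}
\begin{proof}
Take a rank one point of $\cZ$ over an algebraically closed field $C'$. The ring $B^+$ is a product of complete DVRs, one for each distinct point of $D$, and all the data decompose accordingly. Consider one factor $\fo$, with uniformizer $\xi=\varpi-[z]$, at a point of multiplicity $\mu$. It suffices to show that the data at this point are defined after adjoining at most $4\mu r$ elements to $C$, and at most $4\mu r-1$ if $\mu\geq2$.

The Teichm\"uller elements form a set $\Theta$ surjecting onto the residue field of $\fo$, which is algebraically closed. A complete algebraically closed subfield $C_1\subset C'$ containing $C$ and $z$ gives a subring $\fo_1\subset\fo$ as in \S\ref{ss:count}.

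\emph{Step 1: the ideals.} Lift $x$ to $\fv(\fo)$ and let $\chi(x)=(P,Q)$. The ideal $K=(P,Q)$ has colength $\mu$. By Lemma \ref{l:mat}, $x$ gives an ideal $J\supset K$. The point of $\cQ_4$ gives a second ideal $I\supset K$. Apply Lemma \ref{l:two} at each maximal ideal $(\xi,t-[y])$ containing $K$, and intersect the resulting ideals. We get $K\subset H\subset I\cap J$, where $H$ has colength $w=\sum_yw_y\leq\mu$.

Let $C_1$ be obtained by adjoining $z$, the elements $y$, and the parameters from Lemma \ref{l:two}. Their number is at most
\[
1+\sum_y(2w_y-1)\leq2w.
\]
It is at most $2w-1$ unless there is a single $y$ and $K$ is maximal, that is, unless $\mu=1$. The ideals $I,J,H$ are defined over $\fo_1$.

\emph{Step 2: the triple.} We show that $4\mu r-2w$ further elements define $x$ modulo $\xi^{4\mu}$. The argument is the one behind the change of variables formula of motivic integration \cite{DL}.

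Since $P\in H$, the map $\fo[t]_{<n}\to\fo[t]/H$ is onto, and the same holds over $\fo_1$ by faithful flatness. Hence the pairs $(P',Q')\in\fc(\fo)$ with $P',Q'\in H$ are parametrized by an affine-linear map $\alpha:\mathbb{A}^{2n}\to\fc$ over $\fo_1$, whose determinant has valuation $2w$. Let $\beta$ be a basis of $J\cap\fo_1[t]_{<n}$, and put
\[
\Phi:\GL_n\times\mathbb{A}^{2n}\to\fv,\qquad\Phi(h,c')=h\beta^{-1}\cdot s(\alpha(c')).
\]
The affine-linear map $\beta^{-1}\cdot s\circ\alpha$ takes integral values because $H\subset J$. So $\Phi$ is a morphism over $\fo_1$. By Lemma \ref{l:mat}, $x=\Phi(\zeta)$ for some $\fo$-point $\zeta$, and the Jacobian of $\Phi$ has valuation $2w$ at every $\fo$-point.

Write $\zeta=\zeta_0+\xi^{2\mu}\zeta_1$, where each coordinate of $\zeta_0$ has the form $\sum_{l<2\mu}\theta_l\xi^l$ with $\theta_l\in\Theta$. Adjoining $2\mu r$ elements defines $\zeta_0$. We have
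\[
x\equiv\Phi(\zeta_0)+\xi^{2\mu}d\Phi_{\zeta_0}(\zeta_1)\pmod{\xi^{4\mu}}.
\]
Put $d\Phi_{\zeta_0}$ in Smith normal form over the DVR obtained so far. Its elementary divisors $\xi^{\kappa_1},\dots,\xi^{\kappa_r}$ satisfy $\sum\kappa_l=2w\leq2\mu$. So $d\Phi_{\zeta_0}(\zeta_1)$ modulo $\xi^{2\mu}$ is defined by $\sum_l(2\mu-\kappa_l)=2\mu r-2w$ more elements.
\end{proof}

\section{Deformation over $\Spd\cO$---duality}\label{s:dual}
Let $\bA$ be the restriction of $\bK$ to the locus where $D$ has a multiple point, extended by zero. We use the same letter for its pullbacks. On $\cX_4$ it is the direct image of $\Lambda$ from $\cZ$. The goal of this section is to prove that $\sRHom(\bA,\Lambda)$ lies in degrees $\geq2$ on a suitable open subspace $\cU\subset\cX_4$.

\subsection{An integral chart}
Call $\xi\in W(R^+)$ \emph{admissible} if $\xi\in\varpi^mW(R^+)^\times+[\epsilon]W(R^+)$. Equivalently, its first $m$ Teichm\"uller coordinates lie in $\epsilon R^+$ and the next one is a unit of $R^+$. This is a quasicompact open condition on $\WW$. Admissible elements lie in the Jacobson radical of $W(R^+)$.

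\begin{lemma}\label{l:adm}
\begin{enumerate}
\item[]
\item An admissible element is v-locally a unit times a product \eqref{eq:xi}. In particular, it defines a point of $\Div$.
\item Let $\xi$ be a product \eqref{eq:xi}. Then $\xi$ is a nonzerodivisor on $\WW$, and $\WW/\xi^4$ is a successive extension of $4m$ closed unit discs over untilts of $S$. The map $\WW/\xi^4\to B^+/\xi^4$ is a quasicompact open immersion. Multiplication by $[\epsilon]$ is injective on $\WW/\xi^4$, and $\bigcap_\nu[\epsilon^\nu](\WW/\xi^4)=0$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) First let $\xi$ be given over a geometric point $(C',C'^+)$. By the factorization theorem of Fargues--Fontaine \cite[\S2.4]{FF}, $\xi=u\prod_{s=1}^m(\varpi-[z_s])$ with $z_s\in C'^{\circ\circ}$ and $u\in W(\cO_{C'})^\times$. Reducing modulo $W(C'^{\circ\circ})$ shows that $u\in W(C'^+)^\times$. Reducing modulo $\varpi-[z_s]$ shows that $z_s^m\in\epsilon C'^+$. The factorizations with $z_s^m\in\epsilon R^+$ thus form a quasicompact space over the admissible locus, surjective on points. Such a map is a v-cover.

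(2) Each factor $\varpi-[z_s]$ is a nonzerodivisor and defines an untilt. Modulo this factor, $\WW\to B^+$ is the inclusion $\cO^{\sharp+}\subset\cO^\sharp$ of the closed disc in the affine line, and $[\epsilon]$ is a pseudo-uniformizer. The assertions follow by induction on the number of factors. Here we use that an extension is v-locally a product over its quotient, and that being a quasicompact open immersion is v-local.
\end{proof}

Let $\cV\subset\fv(\WW)=\WW^r$ be the quasicompact open subspace where $\Delta(x)$ is admissible. It is stable under translation by $[\epsilon]\WW^r$. By Lemma \ref{l:adm}(1) it maps to $\cX_4$. Let $\cU$ be the image sheaf. If $x\in\cV$ and $x'\equiv x$ modulo $\Delta(x)^4$, then $\Delta(x')$ is a unit multiple of $\Delta(x)$. Together with Lemma \ref{l:adm}(2), this gives
\begin{equation}\label{eq:rel}
\cV\times_\cU\cV=\{(x,x')\mid x\in\cV,\ x'-x\in\Delta(x)^4\WW^r\}.
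\end{equation}

\begin{lemma}
The subsheaf $\cU\subset\cX_4$ is open and quasicompact.
\end{lemma}
\begin{proof}
It is quasicompact because $\cV$ is. Openness is v-local, so consider an $S$-point $(D,\bar x)$ of $\cX_4$ with $\cI$ generated by a product $\xi$ as in \eqref{eq:xi}. A necessary condition for it to lie in $\cU$ is that $\bar x\in(\WW/\xi^4)^r$, and this condition is open. Assume it holds, and choose v-locally a lift $x\in\WW^r$. Then $\Delta(x)=\xi u$ with $u\in\WW$, by the injectivity in Lemma \ref{l:adm}(2).

If $\Delta(x)$ is admissible, then $u$ is a unit modulo $W(R^{\circ\circ})$, hence a unit, and $(D,\bar x)$ is the image of $x\in\cV$. Conversely, if $(D,\bar x)$ is the image of $x'\in\cV$, then $x\equiv x'$ modulo $\Delta(x')^4$, so $\Delta(x)$ is admissible. Thus membership in $\cU$ is an open condition.
\end{proof}

\subsection{Neighborhoods of the diagonal}
For $\nu\geq1$ and $x,x'\in\cV$, write $x\sim_\nu x'$ if $x'\equiv x$ modulo the ideal sheaf $(\Delta(x)^4,[\epsilon^\nu])\subset\WW$. In that case $\Delta(x')$ is a unit multiple of $\Delta(x)$ modulo $[\epsilon^\nu]$, so
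\begin{equation}\label{eq:ideal}
(\Delta(x)^4,[\epsilon^\nu])=(\Delta(x')^4,[\epsilon^\nu]).
\end{equation}
Hence $\sim_\nu$ is an equivalence relation containing \eqref{eq:rel}. By Lemma \ref{l:adm}(2) it is quasicompact open, and the intersection over all $\nu$ is \eqref{eq:rel}. These relations therefore descend to quasicompact open equivalence relations
\[
\cU\times\cU\supset T_1\supset T_2\supset\cdots
\]
whose intersection is the diagonal. Let $\tau:T_1\to\cU$ be the first projection.

\begin{lemma}\label{l:tube}
The complex $\tau_!\Lambda_{T_2}$ is v-locally isomorphic to $\Lambda[-2e]$. For $\nu\geq2$, the map $\tau_!\Lambda_{T_\nu}\to\tau_!\Lambda_{T_2}$ is an isomorphism.
\end{lemma}
\begin{proof}
We may base change along $\cV\to\cU$, keeping the notation $T_\nu$. Let $x$ be the tautological point and $\xi=\Delta(x)$. Consider the groups
\[
T^{\mathrm{lin}}_\nu=[\epsilon^{\nu-1}](\WW/\xi^4)^r\subset(B^+/\xi^4)^r
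\]
over $\cV$. Locally they are compatible successive extensions of $e$ closed discs. A torsor under a closed disc has compactly supported cohomology $\Lambda(-1)[-2]$, and shrinking the radius induces an isomorphism. So the lemma holds for $T^{\mathrm{lin}}_\nu$ in place of $T_\nu$.

Now consider the two maps over $\cV$
\[
T_1\xleftarrow{\ q\ }\cV\times\WW^r\xrightarrow{\ q'\ }T^{\mathrm{lin}}_1,
\]
where $q(z)$ is the image of $x+[\epsilon]z$ in $\cU$, and $q'(z)=z\bmod\xi^4$. The map $q'$ is acyclic. The map $q$ is surjective by \eqref{eq:rel} and \eqref{eq:ideal}. By \eqref{eq:rel} and the injectivity of $[\epsilon]$, we have
\[
q(z)=q(z')\iff z'-z\in\Delta(x+[\epsilon]z)^4\WW^r.
\]
So the base change of $q$ along itself is a projection with fiber $\WW^r$, and $q$ is acyclic too. Using the injectivity of $[\epsilon]$ again,
\[
q^{-1}(T_\nu)=\{z\equiv0\bmod(\xi^4,[\epsilon^{\nu-1}])\}=q'^{-1}(T^{\mathrm{lin}}_\nu).
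\]
Let $\tau':T_1^{\mathrm{lin}}\to\cV$ be the projection. By \ref{r:acyc} we obtain isomorphisms
\[
\tau_*\Lambda_{T_\nu}\cong\tau_*q_*q^*\Lambda_{T_\nu}=\tau'_*q'_*q'^*\Lambda_{T_\nu^{\mathrm{lin}}}\cong\tau'_*\Lambda_{T_\nu^{\mathrm{lin}}},
\]
compatible as $\nu$ varies.

It remains to replace $\tau_*$ and $\tau'_*$ by $\tau_!$ and $\tau'_!$ for $\nu\geq2$. By the definition of these functors, this is possible if the closure of $T_2$ in $\cV\times\cX_4$ lies in $T_1$, and likewise in the linear case. The closure consists of specializations of points of $T_2$. Let $(x,y)$ be a $(C',C'^+)$-point whose rank one generization lies in $T_2$. After enlarging $C'$, that generization of $y$ is the image of $x+[\epsilon^2]z$ with $z\in W(\cO_{C'})^r$. Since $\epsilon\cO_{C'}\subset C'^+$, we have $x+[\epsilon^2]z\in x+[\epsilon]W(C'^+)^r$. This defines a $(C',C'^+)$-point of $T_1$, which equals $(x,y)$ because $\cX_4$ is separated. The linear case is identical.
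\end{proof}

\begin{lemma}\label{l:split}
Let $S\to\cU$ be a map from a spatial diamond. Let $T=S\times_{\cU,\tau}T_2$, with projection $\tau_S:T\to S$. For every complex $G$ on $T$, the complex $\RHom_T(G,\Lambda)$ is a direct summand of $\RHom_S(\tau_{S,!}G,\tau_{S,!}\Lambda)$.
\end{lemma}
\begin{proof}
By adjunction, it suffices to find a left inverse of the unit $\Lambda\to\tau_S^!\tau_{S,!}\Lambda$. Let $p_1,p_2:T\times_ST\to T$ be the projections, let $\delta$ be the diagonal, and put $G'=p_1^!p_{1,!}\Lambda$. This complex is bounded below. The base change map $p_2^*\tau_S^!\tau_{S,!}\Lambda\to G'$ carries the unit to the unit. So it is enough to show that the unit induces an isomorphism $\Lambda\to\delta^*G'$.

Since $T_2$ is an equivalence relation, $p_1$ is the pullback of $\tau:T_2\to\cU$ along the second coordinate $T\to\cU$. Let $O_\nu\subset T\times_ST$ be the pullback of $T_\nu$, for $\nu\ge2$. By Lemma \ref{l:tube}, the unit gives an isomorphism
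\[
\Lambda\xrightarrow{\ \sim\ }\sRHom(p_{1,!}\Lambda_{O_\nu},p_{1,!}\Lambda)=(p_1|_{O_\nu})_*(G'|_{O_\nu}).
\]
The $O_\nu$ are spatial and their limit is $\delta(T)$. By continuity of \'etale cohomology \cite[Proposition 14.9]{S}, the colimit of the right side over $\nu$ is $\delta^*G'$.
\end{proof}

\subsection{A vanishing theorem}
\begin{prop}\label{p:van}
On $\cU$, the complex $\sRHom(\bA,\Lambda)$ lies in degrees $\geq2$.
\end{prop}
\begin{proof}
Let $\jmath:O\to\cU$ be separated \'etale with $O$ quasicompact, and put $G=\jmath_!\jmath^*\bA$. We must show that $\RHom_\cU(G,\Lambda)$ lies in degrees $\geq2$. The second projection $T_2\to\cU$ is a v-cover. By descent, it suffices to prove the same bound on each term
\[
T=\{(y_0,\dots,y_l,y)\in\cU^{l+2}\mid y_0\sim_2y,\ \dots,\ y_l\sim_2y\}
\]
of its \v{C}ech nerve, with $G$ pulled back through the coordinate $y$.

Let $S\subset\cU^{l+1}$ be the quasicompact open subspace of mutually equivalent $(y_0,\dots,y_l)$. Map it to $\cU$ by $y_0$. Then $T=S\times_\cU T_2$, as in Lemma \ref{l:split}. By base change, $\tau_{S,!}G$ is the compactly supported direct image of $\Lambda$ from $T\times_\cU O\times_{\cX_4}\cZ$. This space is quasicompact, and it is separated \'etale over $\cZ\times S$. By Proposition \ref{p:dim} and \ref{r:dim}, $\tau_{S,!}G$ lies in degrees $\leq2e-2$. By Lemma \ref{l:tube}, $\tau_{S,!}\Lambda$ lies in degree $2e$. Lemma \ref{l:split} now gives the bound.
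\end{proof}

\section{Proof of the local main theorem}\label{s:pf}

\subsection{Extending endomorphisms}
Let $\cC^{\mathrm{red}}\subset\cC_5$ be the open subspace where $D$ has no multiple point.

\begin{prop}\label{p:ext}
There is an open neighborhood $\cC'\subset\cC_5$ of $c^0$, independent of $\Lambda$, such that restriction is a ring isomorphism
\[
\End(\bK|_{\cC'})\xrightarrow{\ \sim\ }\End(\bK|_{\cC'\cap\cC^{\mathrm{red}}}).
\]
\end{prop}
\begin{proof}
All products in this proof are over $\Div$. The smooth group $\cG=\GL_n(B^+/\cI^4)$ acts on $\cX_4$ over $\cC_4$, so $\bA$ is equivariant. The action map $\cG\times\cU\to\cX_4$ is smooth. Its image $\cU'$ is open and $\cG$-stable. By Proposition \ref{p:van} and smooth pullback, $\sRHom(\bA,\Lambda)$ lies in degrees $\geq2$ on $\cU'$, and on every space smooth over $\cU'$.

By Lemma \ref{l:mat}(1), $\cX_\infty\to\cQ_5$ is a torsor under
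\[
\cG_\infty=\GL_n(B^+)\times(\cI^5)^{\oplus2n}.
\]
The first factor changes the basis $\beta$, and the second changes the lift of $c$. The matrix $\beta^{-1}$ has entries in $\cI^{-1}$, so the second factor does not change $\beta^{-1}\cdot s(c)$ modulo $\cI^4$. Hence the preimage of $\cU'$ in $\cX_\infty$ is $\cG_\infty$-stable. It descends to an open subspace $\cQ'\subset\cQ_5$.

We claim that $\cQ'$ contains $\rho^{-1}(c^0)$. A $(C',C'^+)$-point of this fiber is an element of $M_{a,b}(C')$, which equals $M_{a,b}(C'^+)$ by properness. It is thus a $c^0$-lattice over the local ring $W(C'^+)$. A basis gives $x\in\fv(W(C'^+))$ with $\Delta(x)=\Delta(c^0)\in\varpi^m\cO^\times$. So $x\in\cV$, and the claim follows. As $\rho$ is proper,
\[
\cC'=\cC_5-\rho(\cQ_5-\cQ')
\]
is an open neighborhood of $c^0$.

Let $\cX'_5$ and $\cX'_\infty$ be the preimages of $\cC'$. The \v{C}ech nerve of the v-cover $\cX'_\infty\to\rho^{-1}(\cC')$ has terms $\cX'_\infty\times\cG_\infty^l$. In the sequence
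\[
\cX'_\infty\times\cG_\infty^l\longrightarrow\cX'_5\times\cG^l\longrightarrow\cU',
\]
the first map is acyclic and the second is smooth. Hence $\RHom(\bA,\Lambda)$ lies in degrees $\geq2$ on every term of the nerve. By descent the same holds for
\[
\RHom_{\rho^{-1}(\cC')}(\bA,\Lambda)=\RHom_{\cC'}(\bA,\bK).
\]
The proposition follows by applying $\Hom(-,\bK)$ to the exact triangle $\bK\otimes\Lambda_{\cC^{\mathrm{red}}}\to\bK\to\bA$ on $\cC'$.
\end{proof}

\subsection{The proof}
By Lemma \ref{l:12}, only part (1) remains. Over $\cC^{\mathrm{red}}$, the orderings of the points of $D$ form a $\Sigma_m$-torsor. On this torsor, $B^+$ is a product of $m$ rings. A subset of $\{1,\dots,m\}$ defines a section of $\rho$: take the lattice $QV$ in the factors belonging to the subset, and $V$ in the others. At a geometric point $V/QV$ has length one in each factor, so these sections give every lattice exactly once. By \cite[Lemma 12.5]{S}, $\cQ_5$ is their disjoint union over the torsor.

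Thus $\bK|_{\cC^{\mathrm{red}}}$ is the local system attached to the $\Sigma_m$-module $(\Lambda^2)^{\otimes m}$, and $\bS_m$ acts on it. By \ref{n:schur}, $\mathbf{e}_i$ acts as the projector defined by $\cQ_{5,i}$, and $\mat0110$ acts as $\iota^*$.

By Proposition \ref{p:ext}, the action extends uniquely to $\bK|_{\cC'}$. The projectors and $\iota^*$ are defined on all of $\cC'$, so by uniqueness they still agree with $\mathbf{e}_i$ and $\mat0110$. Taking the stalk at $c^0$ and using \eqref{eq:stalk}, we obtain the required action on $H^j(M_{a,b}\otimes\kb,\Lambda)$.

The absolute Galois group of $k((\epsilon))$ acts on $C$ and on all the spaces above. It preserves $c^0$ and $\cC'$. It commutes with $\bS_m$ over $\cC^{\mathrm{red}}$, hence over $\cC'$ by uniqueness. This group surjects onto $\Gal(\kb/k)$ and \eqref{eq:stalk} is equivariant, so the action of $\bS_m$ commutes with $\Frob_k$.

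Finally, the formation of $\bK$ commutes with derived change of the finite coefficient ring $\Lambda$, by the projection formula. The actions are compatible with this change, again by uniqueness. Passing to the inverse limit gives the action on $H^j(M_{a,b}\otimes\kb,\ZZ_\ell)$. \qed

\end{document}
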